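\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\sign}{sign}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\p}[1]{\bigskip\noindent\textbf{#1.}}

\title{Mapping class group actions on manifolds over a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

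\begin{document}

\begin{abstract}
Let a finite-index subgroup of $\Mod(S_g)$ act by homeomorphisms on a compact manifold $Y$, compatibly up to homotopy with a $\pi_1$-surjective map $Y\to S_g$. We prove that if $\dim Y\le 2n+2$ and $g$ is large, then the Euler class satisfies $3\cdot5\cdots(2n+1)\,e^n=0$ in the equivariant cohomology of $Y$. We construct actions showing that the dimension and the coefficient are optimal for every $n$. For $g\ge60$ it follows that five is the least dimension of a compact manifold with fundamental group $\pi_1(S_g)$ on which $\Mod(S_g)$ is realized, even virtually, and that the circle bundle of Euler number $k$ carries a virtual realization exactly when $k$ divides $6g-6$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_g$ be a closed oriented surface of genus $g\ge2$, put $\Pi=\pi_1(S)$, and write $X_g^k$ for the circle bundle over $S$ with Euler number $k$. Let $\Homeo^+(X_g^k)$ consist of the homeomorphisms that preserve, up to homotopy, the orientations of the base and of the fiber. Its group of components is an extension
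\begin{equation}\label{eq:SES}
1\to H^1(S;\Z)\to\Mod(X_g^k)\to\Mod(S)\to1.
\end{equation}
Chen--Tshishiku \cite{CT} showed that the class of this extension is killed by $2g-2$, and that it vanishes exactly when $2g-2$ divides $k$. They asked when $\Homeo^+(X_g^k)\to\Mod(S)$ splits. It does for the unit tangent bundle, although $\Homeo^+(S)\to\Mod(S)$ does not split \cite{Markovic,MS}. Thus the homotopy action of $\Mod(S)$ on $S$ becomes a true action on a larger manifold. We study this phenomenon in general.

Say that $\Gamma<\Mod(S)$ \emph{acts on $Y$ over $S$} if $Y$ is a compact connected topological manifold, possibly with boundary, $\Gamma$ acts on $Y$ by homeomorphisms, and there is a $\pi_1$-surjective map $f:Y\to S$ with $f\circ\gamma\simeq\gamma\circ f$ for all $\gamma\in\Gamma$. The map $f$ need not be a fibration, and the action need not preserve its fibers.

\begin{question}\label{q:main}
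On which manifolds does $\Mod(S)$, or a subgroup of finite index, act over $S$?
\end{question}

Given such an action, the preimage $G$ of $\Gamma$ in the pointed mapping class group $\Mod(S,*)$ acts on the $\Pi$-cover $\widehat Y$ of $Y$. The Euler class $e\in H^2(\Mod(S,*);\Z)$ therefore defines a class, also written $e$, in the Borel equivariant cohomology $H^*_G(\widehat Y;\Z)=H^*_\Gamma(Y;\Z)$.

Call $\Gamma$ \emph{twist-rich} if it contains a nontrivial power of every separating Dehn twist. Finite-index subgroups of $\Mod(S)$, of the Torelli group and of the Johnson kernel are twist-rich. Our main result is a vanishing theorem that assumes no regularity. Write $(2n+1)!!=3\cdot5\cdots(2n+1)$.

\begin{mainthm}\label{thm:A}
For each $n\ge1$ there is an integer $g_n$, with $g_1=60$, for which the following holds. If $g\ge g_n$ and a twist-rich group $\Gamma$ acts on $Y$ over $S$ with $\dim Y\le2n+2$, then
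\[(2n+1)!!\;e^n=0\quad\text{in }H^{2n}_\Gamma(Y;\Z).\]
In particular, if $g\ge60$ and $\dim Y\le4$, then $6g-6$ annihilates the image of $f^*:H^2(S;\Z)\to H^2(Y;\Z)$.
\end{mainthm}

Neither the dimension bound nor the coefficient can be improved.

\begin{mainthm}\label{thm:B}
For all $g\ge2$ and $n\ge1$, the group $\Mod(S)$ acts over $S$ on the $(2n+1)$-manifold
\[Y_1=X_g^{6g-6},\qquad Y_n=S\times S^{2n-1}\quad(n\ge2).\]
If $g$ is large compared with $n$, then in $H^*_{\Mod(S)}(Y_n;\Z)$ the class $e^{n-1}$ has infinite order and $e^n$ has order exactly $(2n+1)!!$.
\end{mainthm}

Together the two theorems determine how far a surface must be stabilized before its mapping class group can be realized.

\begin{corollary}\label{cor:five}
Let $g\ge60$ and let $\Gamma$ be twist-rich. Among manifolds with fundamental group $\Pi$ on which $\Gamma$ acts over $S$, the least dimension is five.
\end{corollary}

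\begin{corollary}\label{cor:spheres}
Fix $m\ge1$ and let $g$ be sufficiently large. Some finite-index subgroup of $\Mod(S)$ acts on $S\times S^m$ over $S$ if and only if $m$ is odd and $m\ge3$.
\end{corollary}

\p{Connection to circle bundles}
The extension \eqref{eq:SES} has a torsion class, so it always splits over a subgroup of finite index. For homeomorphisms a divisibility condition survives, and it goes in the opposite direction from the one in \cite{CT}.

\begin{corollary}\label{cor:circle}
For $g\ge60$, the surjection $\Homeo^+(X_g^k)\to\Mod(S)$ splits over some finite-index subgroup if and only if $k$ divides $6g-6$.
\end{corollary}

Al Beaini--Chen--Tshishiku \cite{ACT} asked whether the whole mapping class group of the unit tangent bundle is realized by homeomorphisms. In large genus it is not, even virtually, and the same holds for every circle bundle.

\begin{corollary}\label{cor:modX}
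For $g\ge60$ and $k\in\Z$, the surjection $\Homeo^+(X_g^k)\to\Mod(X_g^k)$ does not split over any finite-index subgroup.
\end{corollary}

We do not expect the bound $60$ to be optimal. We also do not address the uniqueness or smoothability of the actions that exist.

\p{Previous work and proof techniques}
The closest earlier result is in \cite{ACT}: the map $\Homeo^+(X_g^k)\to\Mod(S)$ does not split if $g=4l-1$ and $2p(2g-2)$ divides $k$ for an odd prime $p$ dividing $l$. That proof, like the one of Chen--Salter \cite{CS} for $Y=S$, uses fixed sets of finite-order elements, so it does not apply to torsion-free subgroups. Chen--Markovic \cite{CM} ruled out area-preserving realizations of the Torelli group on $S$. In the smooth category, Souto \cite{Souto} ruled out realizations of the extended mapping class group on the unit tangent bundle for $g\ge12$. Morita \cite{Morita} ruled out virtual realizations on $S$ in large genus, using the Bott vanishing theorem to kill a power of $e$. Theorem \ref{thm:A} is a topological substitute for that vanishing, valid in every dimension.

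The proof of Theorem \ref{thm:A} has three steps. First we construct an equivariant family of open ``half-spaces'' in $\widehat Y$. The construction is a form of Handel's global shadowing \cite{Handel}, which Markovic \cite{Markovic} introduced to the realization problem. Second, we show that $2n+3$ half-spaces arranged like the sides of a star polygon can have a common point only if $\dim Y\ge2n+3$. The reason is that Dehn twists force the homology of the intersection to stay constant as the half-spaces move. The finite-rank argument used here resembles the construction of the discrete Conley index. Third, we record the half-spaces containing a point as a function on the circle at infinity. By the second step and the Sturm--Hurwitz theorem, its Fourier coefficients of orders $1,3,\dots,2n+1$ never vanish simultaneously, and this kills an Euler class. The angle measures needed here are modeled on Kontsevich's combinatorial circle bundles \cite{Kontsevich}. Theorem \ref{thm:B} uses the same space of functions, together with the classical solution of Markov's moment problem \cite{KN}.

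\p{Section outline}
Section \ref{sec:handles} contains the surface topology. The first two steps are carried out in \S\ref{sec:half}, and the third in \S\ref{sec:euler}. We prove Theorem \ref{thm:B} in \S\ref{sec:examples} and the corollaries in \S\ref{sec:cor}.

\section{Handles and the circle at infinity}\label{sec:handles}

\subsection{Lifting the action}\label{sec:setup}
We prove Theorem \ref{thm:A} in slightly greater generality, which is needed only for Corollary \ref{cor:modX}. Through \S\ref{sec:euler}, $\Delta$ is a group with a homomorphism to $\Mod(S)$ that acts on $Y$ over $S$ in the sense above, and $\Gamma$ is a normal subgroup of $\Delta$ that maps isomorphically onto a twist-rich group. We will show that $(2n+1)!!\,e^n=0$ in $H^{2n}_\Delta(Y;\Z)$. Put
\[q=n+1,\qquad r=2q+1=2n+3,\]
and assume $g\ge12r$.

Fix a hyperbolic metric on $S$, with universal cover $\HH$. The group $\Mod(S,*)\cong\Aut^+(\Pi)$ acts on $\partial\HH$, and we take $e$ to be the Euler class of this action. It restricts to $\pm(2g-2)$ times a generator of $H^2(\Pi;\Z)$; see \cite[\S5.5]{FM}.

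Let $G=\Delta\times_{\Mod(S)}\Mod(S,*)$. An element $(\gamma,\alpha)\in G$ acts on $\widehat Y$ by the unique lift $\tilde\gamma$ of $\gamma$ such that $\tilde\gamma x=\alpha(x)\tilde\gamma$ for all $x\in\Pi$. The map $f$ lifts to a proper $\Pi$-equivariant map $F:\widehat Y\to\HH$. We use it to form the compactification $\overline Y=\widehat Y\sqcup\partial\HH$, in which $y_j\to\xi\in\partial\HH$ when $F(y_j)\to\xi$. Then $F$ extends by the identity to $\overline Y\to\overline\HH$. Since $\Pi$ acts cocompactly on $\widehat Y$, the relation $\tilde\gamma x=\alpha(x)\tilde\gamma$ shows that $G$ acts on $\overline Y$ by homeomorphisms.

\subsection{Bouquets}
A \emph{sector} is a compact subsurface $V\subset S$ of genus between $1$ and $g-1$ whose boundary is a single curve passing through $*$. A \emph{handle} is a sector of genus one, up to isotopy fixing $*$. A \emph{bouquet} is a finite set of handles, or of sectors, with representatives that meet pairwise only in $*$. We list the members of a bouquet in counterclockwise cyclic order around $*$.

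The handles of a bouquet contained in a sector $V$ are linearly ordered. By the change of coordinates principle, new handles can be inserted at any places in a bouquet, as long as the total genus does not exceed that of the ambient surface $S$ or $V$.

For handles in $V$, write $a\to b$ if $(a,b)$ is a bouquet in $V$ in this order. Let $<$ be the transitive closure of $\to$. Let $\tau_V\in\Mod(S,*)$ be the Dehn twist about a push-off of $\partial V$ into $V$, with the handedness specified in Lemma \ref{lem:twist}. It fixes every handle that meets $V$ only in $*$. Its image in $\Mod(S)$ is a separating twist, so a positive power of $\tau_V$ lies in the image of $G$.

A \emph{tethered chain} is a pair of simple closed curves crossing once, together with an arc joining the second curve to a specified part $P$ of the boundary. When $P$ is collapsed to $*$, a neighborhood of a tethered chain is a handle.

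\begin{theorem}[Hatcher--Vogtmann {\cite[Prop.\ 5.5]{HV}}]\label{thm:HV}
Let $R$ be a compact connected oriented surface of genus $h$, and let $P\subset\partial R$ be a nonempty finite union of disjoint open intervals and circles. The complex $TCh(R,P)$ of isotopy classes of systems of disjoint tethered chains is $(h-3)/2$-connected.
\end{theorem}

\begin{lemma}\label{lem:twist}
Let $V$ be a sector of genus at least two. The following hold for one choice of handedness of $\tau=\tau_V$.
\begin{enumerate}
\item If $(a_1,\dots,a_k)$ is a bouquet of handles in $V$, then so is $(a_2,\dots,a_k,\tau a_1)$.
\item If $a\to b$, then $b<\tau^ma$ and $\tau^{-m}b<a$ for all $m\ge1$.
\item If $V$ has genus at least three, then any two handles $a,b$ in $V$ satisfy $\tau^{-m}a<b<\tau^ma$ for large $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
View the handles as tori tethered to an interval of $\partial V$. Slide the end of the first tether away from the others and around $\partial V$, until it returns to the interval after the last tether. This changes $a_1$ by a boundary twist and proves (1). So $a\to b$ implies $b\to\tau a$. Every $a$ has such a $b$, so $a<\tau a$ always, and (2) follows. Statement (3) holds with $m=1$ if $a\to b$ or $b\to a$. By Theorem \ref{thm:HV}, any two handles are joined by a sequence of such pairs.
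\end{proof}

\subsection{Arcs at infinity}
Thicken $*$ to a disk $D$, so that the tori of a bouquet are attached to $D$ along disjoint arcs. Let $\widetilde D\subset\HH$ be the lift at the basepoint. For a handle $a$, the lift of $a$ adjacent to $\widetilde D$ is separated from $\widetilde D$ by one of its boundary lines. Let $I_a\subset\partial\HH$ be the closed arc on the far side of this line. We call its initial endpoint $\xi_a$ the \emph{marker} of $a$. (Arcs always run counterclockwise.) The arcs $I_a$ of a bouquet are disjoint and have the same cyclic order as the handles.

For a bouquet $(a,b)$, join the two tori by a thin band across $D$ to get a subsurface $\Sigma_{ab}$ of genus two. Lift it so that the band lies in $\widetilde D$. The two sides of the band lie on distinct boundary lines of the lift, which cut off disjoint closed arcs $J_{ab},J_{ba}\subset\partial\HH$. Here $J_{ab}$ is on the side containing the arc of $\partial D$ from $a$ to $b$. These constructions are $\Mod(S,*)$-equivariant.

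If $(a,b,c,d)$ is a bouquet, then $\Sigma_{ab}$ and $\Sigma_{cd}$ are disjoint. The lift of $\Sigma_{cd}$ lies beyond the line cutting off $J_{ba}$, and the lift of $\Sigma_{ab}$ lies beyond the line cutting off $J_{dc}$. Hence
\begin{equation}\label{eq:arcs}
J_{ba}\cup J_{dc}=\partial\HH\qquad\text{and}\qquad[\xi_c,\xi_d]\subset J_{ba}.
\end{equation}

\section{Half-spaces and the dimension of $Y$}\label{sec:half}

\subsection{Construction of half-spaces}
The set $U(a,b)$ below plays the role of the half-plane spanned by the arc from $a$ to $b$.

\begin{proposition}\label{prop:U}
There are open sets $U(a,b)\subset\overline Y$, indexed by the ordered pairs of handles that form a bouquet, such that:
\begin{enumerate}
\item[(U1)] $\gamma U(a,b)=U(\gamma a,\gamma b)$ for all $\gamma\in G$;
\item[(U2)] $U(a,b)\cup U(b,a)=\overline Y$;
\item[(U3)] if $(a,b,c,d)$ is a bouquet, then $U(a,b)$ is disjoint from $U(c,d)$ and from $[\xi_c,\xi_d]$.
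\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cH$ be the space of open half-planes in $\HH$, each taken together with its open arc at infinity. The group $G$ acts on $\cH$ through its action on arcs, and this action preserves disjointness. For $\gamma\in\Delta$ with lift $\tilde\gamma\in G$, and for $y\in\overline Y$, put
\[A^\gamma(y)=\{H\in\cH: F(\tilde\gamma y)\in\tilde\gamma H\}.\]
This set does not depend on the lift, and any two of its members intersect. We have $A^{\gamma\beta}(y)=\tilde\beta^{-1}A^\gamma(\tilde\beta y)$. If $y\in\partial\HH$, then $A^\gamma(y)=A^1(y)$.

A measured geodesic lamination on $S$ without closed leaves defines a $\Pi$-invariant Radon measure $\lambda$ on $\cH$. Write $d_\lambda(A,A')=\lambda(A\triangle A')$. For fixed $\gamma$, the number
\[C_\gamma=\sup_y d_\lambda\big(A^\gamma(y),A^1(y)\big)\]
is finite. Indeed, by $\Pi$-equivariance we may restrict $y$ to a compact subset of $\widehat Y$. Then a half-plane with a sufficiently short arc belongs to neither set, and one with a sufficiently short complementary arc belongs to both. So the symmetric difference stays in a compact subset of $\cH$. It follows that if $\beta\in\Delta$ scales $\lambda$ by $K$, meaning that $\lambda(\tilde\beta A)=K\lambda(A)$ for all $A$, then
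\begin{equation}\label{eq:contract}
d_\lambda\big(A^{\gamma\beta}(y),A^\beta(y)\big)\le C_\gamma/K\qquad\text{for all }y\in\overline Y.
\end{equation}

Let $\Phi_{ab}$ be the set of elements of $\Gamma$ whose mapping class is supported in $\Sigma_{ab}$ and is pseudo-Anosov there. This set is nonempty, by Thurston's construction \cite[\S14.1]{FM} applied to powers of the twists about two separating curves that fill $\Sigma_{ab}$. Each $\varphi\in\Phi_{ab}$ scales one of its two laminations, say $\lambda$, by some $K>1$. By \eqref{eq:contract}, the sets $A^{\varphi^m}(y)$ converge in $d_\lambda$, uniformly in $y$, to a set $A_\varphi(y)$ defined up to null sets.

Let $\cH_{ab}$ be the set of half-planes that contain $J_{ab}$ and whose closure misses $J_{ba}$. It is relatively compact in $\cH$. It has positive measure, because $\lambda$ fills $\Sigma_{ab}$ and so runs through the band. Define
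\[u_\varphi(y)=\lambda\big(A_\varphi(y)\cap\cH_{ab}\big),\qquad U(a,b)=\bigcup_{\varphi\in\Phi_{ab}}\{y:u_\varphi(y)>0\}.\]
The leaves that pass through or end at a given point of $\overline\HH$ form a null set. By dominated convergence, each function $\lambda(A^{\varphi^m}(y)\cap\cH_{ab})$ is continuous on $\overline Y$. So their uniform limit $u_\varphi$ is continuous, and $U(a,b)$ is open.

For (U1), let $\gamma\in\Delta$. Then $A^{\gamma\varphi^m\gamma^{-1}}(\tilde\gamma y)=\tilde\gamma A^{\gamma\varphi^m}(y)$, and $A^{\gamma\varphi^m}(y)\to A_\varphi(y)$ by \eqref{eq:contract}. Thus $A_{\gamma\varphi\gamma^{-1}}(\tilde\gamma y)=\tilde\gamma A_\varphi(y)$. Since $\Gamma$ is normal in $\Delta$, this gives (U1).

For (U2), note that $A_\varphi(y)$ contains exactly one side of almost every leaf, since each $A^{\varphi^m}(y)$ does. Switching sides exchanges $\cH_{ab}$ and $\cH_{ba}$.

For (U3), take $\varphi\in\Phi_{ab}$ and $\psi\in\Phi_{cd}$, with laminations $\lambda$ and $\lambda'$. These elements commute, and each preserves the measured lamination of the other. Applying \eqref{eq:contract} $m$ times gives
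\[d_\lambda\big(A^{\psi^m\varphi^m}(y),A^{\varphi^m}(y)\big)\le mC_\psi K^{-m}.\]
So $A^{\psi^m\varphi^m}(y)$ converges to $A_\varphi(y)$ in $d_\lambda$. By symmetry it converges to $A_\psi(y)$ in $d_{\lambda'}$. If $u_\varphi(y)$ and $u_\psi(y)$ were both positive, then for large $m$ it would contain a member of $\cH_{ab}$ and a member of $\cH_{cd}$. These are disjoint by \eqref{eq:arcs}, a contradiction. Finally, $u_\varphi$ vanishes on $J_{ba}$, which contains $[\xi_c,\xi_d]$.
\end{proof}

If $(a',a,b,b')$ is a bouquet, then (U3) and (U2) give
\begin{equation}\label{eq:nest}
\overline{U(a,b)}\subset\overline Y\setminus U(b',a')\subset U(a',b').
\end{equation}

\subsection{Moving the half-spaces}
For a bouquet of handles $x=(a_1,b_1,\dots,a_r,b_r)$, with indices taken modulo $r$, put
\[O(x)=\bigcap_{i=1}^rU(a_i,b_{i+q}).\]
When $r=5$ these half-spaces are arranged like the sides of a pentagram. Since $q\ge2$, property (U3) shows that $U(a_i,b_{i+q})$ misses the arc between the markers of $a_{i+q+1}$ and $a_{i+q+2}$. These arcs cover $\partial\HH$. So $O(x)$ is an open subset of the manifold $\widehat Y$.

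An \emph{arrangement} is a bouquet $\mathbf V=(V_1,V_1',\dots,V_r,V_r')$ of sectors of genus at least three. A \emph{position} in $\mathbf V$ is a bouquet $x$ with $a_i\subset V_i$ and $b_i\subset V_i'$. Let $O(\mathbf V)$ be the union of the sets $O(x)$ over all positions.

Write $x<x'$ if $a_i'<a_i$ and $b_i<b_i'$ for all $i$. In a sector of genus at least three, a step $a\to b$ can be refined to $a\to c\to b$. So the $2r$ sequences of steps that witness $x<x'$ can be given the same length, and \eqref{eq:nest} yields
\begin{equation}\label{eq:mono}
x<x'\quad\Longrightarrow\quad\overline{O(x)}\subset O(x').
\end{equation}
For the rest of this section, homology has coefficients in $\Z/2$.

\begin{proposition}\label{prop:isotopy}
If an arrangement $\mathbf V^+$ is obtained from $\mathbf V$ by enlarging its sectors, then the inclusion $O(\mathbf V)\subset O(\mathbf V^+)$ induces an isomorphism on homology.
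\end{proposition}

\begin{proof}
Choose a bouquet of three handles in each sector of $\mathbf V$. Number them $0,1,2$, counterclockwise in $V_i'$ and clockwise in $V_i$. Obtain handle $m+3$ from handle $m$ by applying $\tau_{V_i'}$ or $\tau_{V_i}^{-1}$, respectively. By Lemma \ref{lem:twist}(1), any three consecutive handles form a bouquet. Let $x_m$ be the position formed by the handles numbered $m$, and put $O_m=O(x_m)$. By \eqref{eq:mono} and Lemma \ref{lem:twist}(3), the sets $O_m$ increase and exhaust $O(\mathbf V)$.

For $l<m$, let $\rho(l,m)$ be the rank of $H_*(O_l)\to H_*(O_m)$. It is finite, because $O_l$ has compact closure in the manifold $O_m$. (A manifold is a retract of an open subset of Euclidean space, so the inclusion factors through a finite polyhedron.) We claim that
\begin{equation}\label{eq:rank}
\rho(m,m+1)=\rho(m,m+2)=\rho(m+1,m+2).
\end{equation}

In each sector of $\mathbf V$, handles $m+1$ and $m+2$ lie in a subsector of genus two that meets handle $m$ only in $*$. Take a product of powers of the twists in these $2r$ subsectors. By Lemma \ref{lem:twist}(2), suitable exponents give $\gamma\in G$ with $\gamma x_m=x_m$ and $\gamma x_{m+2}<x_{m+1}$. Then
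\[O_m=\gamma O_m\subset\gamma O_{m+2}\subset O_{m+1}\subset O_{m+2}.\]
The first inclusion has rank $\rho(m,m+2)$, since $\gamma$ is a homeomorphism. Hence $\rho(m,m+2)\ge\rho(m,m+1)\ge\rho(m,m+2)$. In the same way, twisting around handles $m$ and $m+1$ gives $\gamma'\in G$ with
\[O_m\subset O_{m+1}\subset\gamma'O_m\subset\gamma'O_{m+2}=O_{m+2},\]
and this proves the second equality.

Let $E_m$ be the image of $H_*(O_m)$ in $H_*(O_{m+1})$. By \eqref{eq:rank}, each map $E_m\to E_{m+1}$ is an isomorphism. So $E_0$ maps isomorphically onto the direct limit $H_*(O(\mathbf V))$. Now repeat the argument in $\mathbf V^+$ with the same handles numbered $0,1,2$. It shows that the same space $E_0$ maps isomorphically onto $H_*(O(\mathbf V^+))$.
\end{proof}

\subsection{The dimension bound}

\begin{proposition}\label{prop:empty}
If $\dim Y<r$, then $O(x)=\varnothing$ for every bouquet $x$ of $2r$ handles.
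\end{proposition}

\begin{proof}
Suppose that $y_0\in O(x)$. We build an essential $r$-cube in $\widehat Y$. Since $g\ge12r$, there is a bouquet of $4r$ sectors of genus three, in consecutive blocks $(V_i^1,V_i^2,V_i^3,V_i^4)$, with $a_i\subset V_i^1$ and $b_i\subset V_i^4$. For a face $\sigma$ of $[0,1]^r$, let $\mathbf V_\sigma$ be the arrangement whose $i$th pair is
\[(V_i^1,V_i^2),\qquad(V_i^3,V_i^4)\qquad\text{or}\qquad(V_i^1,V_i^4),\]
according as the $i$th factor of $\sigma$ is $\{0\}$, $\{1\}$ or $[0,1]$. Put $O_\sigma=O(\mathbf V_\sigma)$, and write $O$ for the set attached to the whole cube. Thus $y_0\in O$. These sets have three properties.

(a) \emph{If $\sigma\subset\sigma'$, then $O_\sigma\subset O_{\sigma'}$.} Given a position in $\mathbf V_\sigma$, choose a position in $\mathbf V_{\sigma'}$ that forms a bouquet with it and has $a_i',a_i,b_i,b_i'$ in this order in each block. Then apply \eqref{eq:nest}.

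(b) \emph{$H_*(O,O_\sigma)=0$.} Let $V_i^{234}$ and $V_i^{123}$ be the sectors spanned by the indicated three sectors. Define $\mathbf V^+$ using $(V_i^1,V_i^{234})$, $(V_i^{123},V_i^4)$ or $(V_i^1,V_i^4)$ in the three cases above. By Proposition \ref{prop:isotopy}, both $O_\sigma$ and $O$ include into $O(\mathbf V^+)$ by homology isomorphisms.

(c) \emph{Opposite facets have disjoint sets $O_\sigma$.} Consider the two facets normal to the $i$th direction. A common point would lie in $U(a,b)\cap U(c,d)$ for some handles $a\subset V^1_{i-q}$, $b\subset V_i^2$, $c\subset V_i^3$, $d\subset V^4_{i+q}$. As $r=2q+1$, these are in cyclic order, contradicting (U3).

By induction on $\dim\sigma$, we choose singular chains $c(\sigma)\in C_{\dim\sigma}(O_\sigma)$ and $c'(\sigma)\in C_{\dim\sigma+1}(O)$ with
\[\partial c'(\sigma)=\begin{cases}c(\sigma)+y_0&\text{if }\dim\sigma=0,\\ c(\sigma)+c'(\partial\sigma)&\text{if }\dim\sigma>0.\end{cases}\]
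This is possible by (b). Indeed, $\partial c'(\partial\sigma)=c(\partial\sigma)$ lies in $O_\sigma$ by (a), so $c'(\partial\sigma)$ is a relative cycle. We get $\partial c(\sigma)=c(\partial\sigma)$, and the chain at each vertex has augmentation $1$.

By (c) and Urysohn's lemma, there is a map $h:\widehat Y\to[0,1]^r$ that sends the compact support of each $c(\sigma)$ into $\sigma$. By induction, $h_*c(\sigma)$ generates $H_{\dim\sigma}(\sigma,\partial\sigma)$. If $o$ is the center of the cube, it follows that
\[H_r\big(\widehat Y,\widehat Y\setminus h^{-1}(o)\big)\ne0.\]
But the homology of a manifold relative to an open subset vanishes above the dimension of the manifold.
\end{proof}

Fix a bouquet of handles $\beta$ and a point $y\in\overline Y$. Call a closed arc of $\partial\HH$ \emph{heavy} if it contains $[\xi_a,\xi_b]$ for some distinct $a,b\in\beta$ with $y\in U(a,b)$. By (U3), any two heavy arcs intersect.

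\begin{corollary}\label{cor:star}
Suppose that $\dim Y<r$. If $s_1,t_1,\dots,s_r,t_r$ are distinct points of $\partial\HH$ in cyclic order, then the arcs $[s_i,t_{i+q}]$ are not all heavy.
\end{corollary}

\begin{proof}
Otherwise, keep only the handles of $\beta$ that witness this; there are at most $2r$. Insert $2r$ new handles, placing $a_i$ in the cyclic order just before $s_i$ and $b_i$ just after $t_i$. By \eqref{eq:nest}, $y$ lies in every $U(a_i,b_{i+q})$. This contradicts Proposition \ref{prop:empty}.
\end{proof}

\section{Euler class computation}\label{sec:euler}

\subsection{Antiperiodic functions}\label{sec:Lambda}
Let $\Lambda$ be the compact convex set of $1$-Lipschitz functions $\delta:\R/2\pi\Z\to\R$ with $\delta(\theta+\pi)=-\delta(\theta)$, with the uniform topology. The Fourier coefficients $\hat\delta(j)$ vanish for even $j$. For each point $\xi$ of the circle, $\Lambda$ contains the function $T_\xi(\theta)=|\theta-\xi|-\pi/2$, where $|\cdot|$ denotes angular distance.

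\begin{lemma}\label{lem:fourier}
There is $\kappa\in(0,0.08]$, depending only on $n$, with the following property. If $\delta\in\Lambda$ and $\hat\delta(1)=\hat\delta(3)=\dots=\hat\delta(2n+1)=0$, then there are real numbers $h\ge0$ and $\theta_j$, $j\in\Z$, such that
\[\theta_{j+r}=\theta_j+\pi,\qquad\theta_{j+1}-\theta_j>2(h+\kappa),\qquad\delta(\theta_{2j})\le h.\]
For $n=1$ one can take $\kappa=0.08$.
\end{lemma}

\begin{proof}
The Sturm--Hurwitz theorem says that a nonzero continuous function on the circle with no frequencies below $r$ changes sign at least $2r$ times. As $r$ is odd and $\delta$ is antiperiodic, there is thus a strictly increasing sequence with $\theta_{j+r}=\theta_j+\pi$ and $\delta(\theta_{2j})\le0$. This is also true for $\delta=0$. Choose $\kappa_\delta>0$ so that all gaps exceed $4\kappa_\delta$. The same sequence works, with $h=\kappa=\kappa_\delta$, for all functions within $\kappa_\delta$ of $\delta$. Compactness gives a uniform $\kappa$.

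Now let $n=1$. Subtract from $\delta$ its average over rotations by multiples of $2\pi/5$. The remainder has no frequencies below $7$, so by Parseval's identity its mean square is at most $1/49$. Hence for some $\theta$, the squared deviations of the five numbers $\delta(\theta+2\pi i/5)$ from their mean sum to at most $5/49$. These numbers then lie in an interval of length $2h$, where $h=\sqrt{10}/14$. So they are all at most $h$, or all at least $-h$. In the second case replace $\theta$ by $\theta+\pi$. Take $\theta_j=\theta+j\pi/5$, and note that $2(h+0.08)<0.62<\pi/5$.
\end{proof}

Fix an integer $N>\pi/\kappa$ and put
\[g_n=\max(12r,\;N+4n+4).\]
For $n=1$ we take $N=40$, so that $g_1=60$. Assume for the rest of this section that $g\ge g_n$ and $\dim Y\le2n+2$.

\subsection{Angle measures}
Let $B$ be the $2n$-skeleton of a $K(\Delta,1)$. Let $E\to B$ be an $S$-bundle with monodromy $\Delta\to\Mod(S)$, equipped with a continuous family of hyperbolic metrics on the fibers. Then $\pi_1(E)=G$. The universal cover $\widetilde E$ is a bundle of hyperbolic planes over $\widetilde B$, and the boundary of each plane is canonically $\partial\HH$.

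\begin{lemma}\label{lem:measure}
There are a number $\epsilon<2\kappa$ and $G$-equivariant choices of a bouquet $\beta(z)$ and a measure $\mu_z$ on $\partial\HH$, for $z\in\widetilde E$, such that:
\begin{enumerate}
\item $\mu_z$ has mass $2\pi$, full support and no atoms, and it varies continuously with $z$;
\item $\beta(z)\subset\beta(z')$ for all $z'$ near $z$;
\item every closed arc of $\mu_z$-measure $\epsilon$ contains a marker of $\beta(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Mod(S,*)$ acts on $\mathcal X=TCh(S\setminus\mathring D,\partial D)$. In the barycentric subdivision of $\mathcal X$, let $\mathcal X_N$ be the subcomplex spanned by the simplices with at least $N$ vertices. We recover $\mathcal X$ from $\mathcal X_N$ by adding the barycenters of the simplices with $k=N-1,\dots,1$ vertices. Each addition cones off a copy of the link of the simplex, which is a tethered chain complex of genus $g-k$. By Theorem \ref{thm:HV}, these links and $\mathcal X$ itself are $(2n+1)$-connected. Therefore so is $\mathcal X_N$.

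Since $E$ has the homotopy type of a $(2n+2)$-complex, there is an equivariant map $\widetilde E\to\mathcal X_N\subset\mathcal X$. Barycentric coordinates in $\mathcal X$ give continuous weights $w_a(z)\le1/N$ on the set of handles, with sum $1$. Their support $\beta(z)$ is a bouquet, and (2) holds. Let $\nu_z$ be the visual probability measure at $z$. For small $\eta>0$ put
\[\frac{\mu_z}{2\pi}=\eta\,\nu_z+(1-\eta)\sum_aw_a(z)\,\frac{\nu_z|_{I_a}}{\nu_z(I_a)}.\]
An arc that contains no marker meets at most one $I_a$ with $a\in\beta(z)$, so its measure is at most $2\pi(\eta+1/N)$. Take $\epsilon=2\pi(2\eta+1/N)$, which is less than $2\kappa$ for small $\eta$.
\end{proof}

The measure $\mu_z$ identifies $\partial\HH$ with the unit circle of a Hermitian line $L_z$. These lines form a line bundle $L$ over $E$ with Euler class $e$. Let $\Lambda_z$ denote the copy of $\Lambda$ associated with the unit circle of $L_z$.

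\subsection{A nowhere vanishing section}

\begin{proposition}\label{prop:section}
Over $\overline W=(\widetilde E\times\overline Y)/G$, the bundle $L\oplus L^{\otimes3}\oplus\dots\oplus L^{\otimes(2n+1)}$ has a nowhere vanishing section $v=(v_1,v_3,\dots,v_{2n+1})$. Moreover, the real inner product $\langle v_1(z,\xi),\xi\rangle$ is positive for all $z\in\widetilde E$ and $\xi\in\partial\HH$.
\end{proposition}

\begin{proof}
Fix $(z,y)$. Measure angles with $\mu_z$, and define heavy arcs using $\beta(z)$ and $y$. Let $\ell(\theta)$ be the infimum of the radii $\rho<\pi$ for which $[\theta-\rho,\theta+\rho]$ is heavy, with $\ell(\theta)=\pi$ if there are none. The function $\ell$ is $1$-Lipschitz, and
\begin{equation}\label{eq:ell}
\pi\le\ell(\theta)+\ell(\theta+\pi)\le\pi+\epsilon.
\end{equation}
The first inequality holds because heavy arcs intersect. The second is clear if $\ell(\theta)\le\epsilon$. Otherwise let $\epsilon<\rho<\ell(\theta)$, and choose markers $\xi_a\in[\theta-\rho,\theta-\rho+\epsilon]$ and $\xi_b\in[\theta+\rho-\epsilon,\theta+\rho]$. Then $y\notin U(a,b)$. So $y\in U(b,a)$ by (U2), and $\ell(\theta+\pi)\le\pi-\rho+\epsilon$.

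Call $\delta\in\Lambda_z$ \emph{admissible} for $(z,y)$ if $\ell<\pi/2+\delta+\kappa$ everywhere. The admissible functions form a convex set. By \eqref{eq:ell}, it contains $\frac12(\ell(\theta)-\ell(\theta+\pi))$. In a local trivialization of $L$, a function admissible for $(z,y)$ is admissible for all nearby pairs. This is because the sets $U(a,b)$ are open, the handles of $\beta(z)$ persist, and the angular coordinates of their markers vary continuously. A partition of unity on $\overline W$ now gives a continuous equivariant choice of admissible functions $\delta=\delta_{z,y}$. Regarding $\theta$ as a unit vector in $L_z$, put
\[v_j(z,y)=-\int\delta(\theta)\,\theta^{\otimes j}\,d\mu_z(\theta)\in L_z^{\otimes j}.\]

Suppose that $v(z,y)=0$, and take $h$ and $\theta_j$ from Lemma \ref{lem:fourier}. By admissibility, the arc with center $\theta_{2i}$ and radius $\pi/2+h+\kappa$ is heavy. Put
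\[s_i=\theta_{2i}-\tfrac\pi2-(h+\kappa),\qquad t_i=\theta_{2i+1}-\tfrac\pi2+(h+\kappa).\]
Then $s_i<t_i<s_{i+1}$. Since $\theta_{2(i+q)+1}=\theta_{2i}+\pi$, the heavy arc just found is $[s_i,t_{i+q}]$. This contradicts Corollary \ref{cor:star}.

Finally let $y=\xi\in\partial\HH$. Within $3\epsilon$ of $\xi$ choose distinct markers $\xi_a,\xi_c,\xi_d,\xi_b$, in this order, with $\xi\in[\xi_c,\xi_d]$. By (U3), $\xi\notin U(b,a)$. So $\xi\in U(a,b)$ and $\ell(\xi)\le3\epsilon$. Now \eqref{eq:ell} and admissibility at $\xi+\pi$ give $\delta(\xi)<-\pi/2+7\kappa$. Hence $\delta<T_\xi+7\kappa$, and antiperiodicity gives $|\delta-T_\xi|<7\kappa$. Since $\int T_\xi(\theta)\cos(\theta-\xi)\,d\theta=-4$, we get
\[\langle v_1(z,\xi),\xi\rangle=-\int\delta(\theta)\cos(\theta-\xi)\,d\theta\ge4-28\kappa>0.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Put $Z=(\widetilde B\times Y)/\Delta$. Since $B$ is a $2n$-skeleton, the restriction $H^{2n}_\Delta(Y;\Z)\to H^{2n}(Z;\Z)$ is injective. The space $W=(\widetilde E\times\widehat Y)/G$ is a bundle of oriented hyperbolic planes over $Z$.

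The zero set of $v_1$ is closed in $\overline W$ and contained in $W$, and $\overline W\to B$ is a bundle with compact fiber. So the zero set lies in the interior of a closed disk subbundle $W_0$ of $W\to Z$. Let $u\in H^2(W_0,\partial W_0;\Z)$ be the Euler class of $L$ relative to $v_1$.

We claim that $u$ is a Thom class. Fix $y\in\widehat Y$, a fiber of $\widetilde E\to\widetilde B$, and a point $o$ in that fiber. For $z\ne o$ in the fiber, let $\xi(z)$ be the endpoint of the ray from $z$ through $o$. Then
\begin{equation}\label{eq:inward}
\langle v_1(z,y),\xi(z)\rangle>0\quad\text{when $z$ is far from $o$.}
\end{equation}
To see this, suppose that $z_j\to\infty$. After passing to a subsequence, there are $x_j\in\Pi$ such that $x_jz_j$ converges to a point $z_\infty$ of the fiber and $x_jo$ converges to some $\xi\in\partial\HH$. Then $x_jy\to\xi$ and $x_j\xi(z_j)\to\xi$. By equivariance, the inner products in \eqref{eq:inward} converge to $\langle v_1(z_\infty,\xi),\xi\rangle>0$. This proves \eqref{eq:inward}. Over the fiber, the unit circle bundle of $L$ is the product with $\partial\HH$, and $z\mapsto\xi(z)$ maps each circle about $o$ homeomorphically onto $\partial\HH$. So $u$ restricts to a generator on each disk fiber, as claimed.

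Let $L'=L^{\otimes3}\oplus\dots\oplus L^{\otimes(2n+1)}$. The product $u\smile e(L')$ is the Euler class of $L\oplus L'$ relative to the section $(v_1,0)$. Over $\partial W_0$, this section is homotopic to $v$ through nowhere vanishing sections. Since $v$ has no zeros on $W_0$, we obtain $u\smile e(L')=0$. By the Thom isomorphism,
\[0=e(L')=(2n+1)!!\,e^n\in H^{2n}(W_0;\Z)\cong H^{2n}(Z;\Z).\]
The last statement of the theorem follows by taking $n=1$ and restricting to $H^2(Y;\Z)$.\qed

\section{Actions on sphere bundles}\label{sec:examples}

In this section $g\ge2$ is arbitrary. We use the disk model of $\HH$, so that $\partial\HH=\R/2\pi\Z$.

\subsection{An action of $\Homeo^+(S^1)$ on $S^{2n+1}$}
To $\delta\in\Lambda$ associate the curve
\[\big\{(a,b)=\big(\theta-\tfrac\pi2-\delta(\theta),\ \theta+\tfrac\pi2+\delta(\theta)\big):\theta\in\R\big\}\subset\R^2.\]
We call the corresponding arcs $[a,b]$ the \emph{arcs of $\delta$}. The sets obtained in this way are exactly the subsets of $\R^2$ that are totally ordered in the product order, that are invariant under $(a,b)\mapsto(b,a+2\pi)$, and on which $a+b$ takes every value. These conditions are preserved when a lift of an element of $\Homeo^+(S^1)$ is applied to both coordinates. This defines a continuous action of $\Homeo^+(S^1)$ on $\Lambda$, in which rotations act by translating $\theta$.

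Let $\Lambda_n$ consist of the piecewise linear functions in $\Lambda$ with slopes $\pm1$ and at most $2(2n+1)$ corners on the circle. Their curves are staircases of horizontal and vertical segments, so $\Lambda_n$ is invariant. The set $\Lambda_0$ is the circle of functions $T_\xi$.

\begin{lemma}\label{lem:sphere}
The map $M(\delta)=(\hat\delta(1),\hat\delta(3),\dots,\hat\delta(2n+1))$, followed by radial projection, is a homeomorphism from $\Lambda_n$ to the unit sphere of $\C^{n+1}$.
\end{lemma}

\begin{proof}
The nonzero real linear functionals on $\C^{n+1}$ pull back to the functionals $\delta\mapsto\int\delta'p$, where $p$ is a nonzero real trigonometric polynomial with odd frequencies at most $2n+1$. On $\Lambda$, such a functional has a positive maximum, attained only when $\delta'=\sign p$. Thus $M(\Lambda)$ is a convex body with $0$ in its interior, and $M$ maps the set of all these maximizers homeomorphically onto the boundary.

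Every maximizer lies in $\Lambda_n$, since $p$ has at most $2(2n+1)$ zeros. Conversely, a function in $\Lambda_n$ has an odd number of corners $\theta_1,\dots,\theta_m$ in $[0,\pi)$, with $m\le2n+1$. It is the maximizer for $p=\pm\prod_i\sin(\theta-\theta_i)$.
\end{proof}

Let $Q=\{\delta\in\Lambda_n:\hat\delta(1)=0\}$. By the lemma, $Q$ is a $(2n-1)$-sphere on which $\SO(2)$ acts linearly with weights $3,5,\dots,2n+1$.

\begin{lemma}\label{lem:slice}
The action map $\PSL_2(\R)\times_{\SO(2)}Q\to\Lambda_n\setminus\Lambda_0$ is a homeomorphism.
\end{lemma}

\begin{proof}
Call $z\in\HH$ \emph{central} for $\delta$ if every arc of $\delta$ subtends an angle of at least $2\pi/3$ at $z$. For each arc, this confines $z$ to a fixed metric neighborhood of a half-plane. So the central points form a convex set. The origin is central exactly when $|\delta|\le\pi/6$. The Bohr--Favard inequality \cite{Bohr} says that a $1$-Lipschitz function on the circle with no frequencies below $m$ is bounded by $\pi/(2m)$. With $m=3$, it shows that the origin is central for every $\delta\in Q$.

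We first prove injectivity. Let $\phi_t\in\PSL_2(\R)$ be the flow of $\sin\theta\,\partial_\theta$. By the Cartan decomposition, it is enough to show that $\delta$ and $\phi_T\delta$ cannot both lie in $Q$ when $T>0$. Suppose they do. By convexity, $\delta_t=\phi_t\delta$ satisfies $|\delta_t|\le\pi/6$ for $0\le t\le T$. The flow $\dot a=\sin a$, $\dot b=\sin b$ reads $\dot\theta=-\sin\theta\sin\delta$, $\dot\delta=\cos\theta\cos\delta$ in the coordinates $(\theta,\delta)$. Thus, almost everywhere,
\[\partial_t\delta_t=\cos\theta\cos\delta_t-\sin\theta\,\partial_\theta(\cos\delta_t).\]
Put $w=\cos^2\theta+\cos2\theta$, so that $w\le2$ and $\int w=\pi$. Integration by parts gives
\[\frac d{dt}\int\delta_t\cos\theta\,d\theta=\int w\cos\delta_t\,d\theta\ge\pi-4\pi\Big(1-\frac{\sqrt3}2\Big)>0.\]
But $\int\delta_t\cos\theta\,d\theta$ vanishes at $t=0$ and at $t=T$, a contradiction.

Next we show that the image is closed. Suppose that $\gamma_j\delta_j\to\delta$ with $\gamma_j\in\PSL_2(\R)$ and $\delta_j\in Q$. If a subsequence of $\gamma_j$ is bounded, then $\delta$ is in the image. Otherwise we may assume that the central points $\gamma_j(0)$ converge to some $\xi\in\partial\HH$. Then every arc of $\delta$ contains $\xi$, that is, $\delta\ge T_\xi$. Antiperiodicity forces $\delta=T_\xi\in\Lambda_0$.

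Both spaces are $(2n+1)$-manifolds, so the map is open by invariance of domain. The target is the complement of a circle in $S^{2n+1}$, so it is connected. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
The group $G=\Mod(S,*)<\Homeo^+(S^1)$ acts on $\widehat Y_n=\Lambda_n\setminus\Lambda_0$ and normalizes $\Pi<\PSL_2(\R)$. By Lemma \ref{lem:slice}, the quotient $Y_n=\widehat Y_n/\Pi$ is the unit sphere bundle of
\[TS^{\otimes3}\oplus TS^{\otimes5}\oplus\dots\oplus TS^{\otimes(2n+1)}.\]
The group $\Mod(S)=G/\Pi$ acts on $Y_n$ and induces the standard outer action on the deck group $\Pi$. So this is an action over $S$. For $n=1$ the bundle has Euler number $\pm(6g-6)$. For $n\ge2$ it is an oriented real bundle of rank at least four with $w_2=0$, and such a bundle over a surface is trivial.

The action of $G$ extends to $\Homeo^+(S^1)\simeq\SO(2)$, and $\widehat Y_n$ deformation retracts $\SO(2)$-equivariantly to $Q$. Hence the Borel construction of $\widehat Y_n$ is a spherical fibration over $BG$ with Euler class $\pm(2n+1)!!\,e^n$. By the Gysin sequence, this class generates the kernel of $H^*(G;\Z)\to H^*_G(\widehat Y_n;\Z)$. Morita \cite{Morita} proved that $e^n\ne0$ in $H^{2n}(\Mod(S,*);\Q)$ when $g$ is large compared with $n$. The statements about orders follow.\qed

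\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:five}]
If $\pi_1(Y)\cong\Pi$, then $f_*$ is an isomorphism, because $\Pi$ is Hopfian. So $f^*$ is injective on $H^2$, and Theorem \ref{thm:A} gives $\dim Y\ge5$. Theorem \ref{thm:B} provides an action on $S\times S^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
Theorem \ref{thm:B} covers odd $m\ge3$. If $m=1$, then $f_*$ kills the center, so $f$ is homotopic to the projection followed by a homotopy equivalence of $S$. Theorem \ref{thm:A} excludes this.

Let $m=2n$. Then $\widehat Y\simeq S^{2n}$, and after passing to a subgroup of index at most two we may assume that $G$ acts trivially on its homology. The Euler class of an oriented $S^{2n}$-fibration is $2$-torsion, so $H^*(G;\Q)\to H^*_G(\widehat Y;\Q)$ is injective. By Theorem \ref{thm:A}, $e^n=0$ in $H^{2n}(G;\Q)$. Since $G$ has finite index in $\Mod(S,*)$, this contradicts Morita's theorem for large $g$.
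\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circle}]
The image of $H^2(S;\Z)$ in $H^2(X_g^k;\Z)$ is $\Z/k\Z$. So the condition is necessary by Theorem \ref{thm:A}.

Conversely, let $6g-6=m|k|$. Then $X_g^k$ is an $m$-fold fiberwise cover of $Y_1$. Write $P'<P$ for the two fundamental groups and $\zeta\in P$ for the class of the fiber, so that $\zeta^m\in P'$. Let $G=\Mod(S,*)$, and let $\widetilde G$ be the group of all lifts of the action on $Y_1$ to the universal cover $\widetilde Y_1$. Then $\widetilde G/P=\Mod(S)$ and $\widetilde G/\langle\zeta\rangle=G$. The element $\zeta$ is central, because $\Homeo^+(S^1)$ is connected.

It suffices to find a finite-index subgroup $G_0<\widetilde G$ with $G_0\cap P\subset P'$. Indeed, we may then take $G_0$ to be normal. Since $[G_0,P']\subset G_0\cap P\subset P'$, the group $G_0$ normalizes $P'$. So the finite-index subgroup $G_0/(G_0\cap P)$ of $\Mod(S)$ acts on $\widetilde Y_1/P'=X_g^k$, as required.

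We use the following standard fact twice. Let $R$ be $\Pi$ or the free group $F_{2g}$, and let $R'<R$ have finite index. Then some finite-index subgroup of $\Aut(R)$ meets the inner automorphism group $R$ inside $R'$. To see this, assume that $R'$ is characteristic. The group $R/R'$ acts faithfully on $H_1(R';\Z)$ by the Lefschetz formula, and hence on $H_1(R';\Z/3)$ by Minkowski's lemma. So the kernel of the action of $\Aut(R)$ on $H_1(R';\Z/3)$ will do.

The universal cover of $\Homeo^+(S^1)$ acts on $\widetilde Y_1$, and the generator of its center acts as $\zeta^{\pm3}$. The preimage of $G$ in this universal cover is the mapping class group $\Mod(S_g^1)$ of the surface with one boundary component, and the central generator corresponds to the boundary twist \cite{Morita2}, \cite[\S5.5]{FM}. So $\Mod(S_g^1)$ has index three in $\widetilde G$. The boundary twist acts on $F_{2g}$ as conjugation by the boundary word. That word has order $m$ in a quotient of $F_{2g}$ isomorphic to the Heisenberg group over $\Z/m$. The fact above therefore gives a finite-index subgroup $G_1<\widetilde G$ with $G_1\cap\langle\zeta\rangle\subset\langle\zeta^m\rangle$.

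Let $\Pi'$ be the image of $P'\cap G_1$ in $\Pi$. Choose a finite-index subgroup $G_2<G$ with $G_2\cap\Pi\subset\Pi'$, and let $G_0$ be the preimage of $G_2$ in $G_1$. An element of $G_0\cap P$ has the form $x\zeta^j$ with $x\in P'\cap G_1$. Then $\zeta^j\in G_1$, so $m$ divides $j$ and $x\zeta^j\in P'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modX}]
By \cite{CT}, the class of \eqref{eq:SES} is killed by $2g-2$. It is therefore the Bockstein of a class in $H^1\big(\Mod(S);H^1(S;\Z/(2g-2))\big)$. A crossed homomorphism to a finite module vanishes on a subgroup of finite index, so \eqref{eq:SES} splits over such a subgroup.

Suppose that a finite-index subgroup $\Delta_0<\Mod(X_g^k)$ is realized by homeomorphisms. By the last paragraph, $\Delta_0$ contains a subgroup $\Gamma$ that maps isomorphically onto a finite-index subgroup of the Torelli group. It also contains a nonzero $t\in H^1(S;\Z)$, and $t$ commutes with $\Gamma$. Apply Theorem \ref{thm:A}, in the form of \S\ref{sec:setup}, to $\Delta=\Gamma\times\langle t\rangle$, and restrict to $\langle t\rangle$. We find that $3e$ vanishes on the mapping torus of $t$.

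This mapping torus is aspherical, and its fundamental group is a central extension of $\Pi\times\Z$ by $\Z$. By the Gysin sequence, $3e\in H^2(\Pi\times\Z;\Z)$ is a multiple of the class of this extension. The component of the extension class in $H^1(\Pi;\Z)\otimes H^1(\Z;\Z)$ is $\pm t\ne0$. On the other hand, $3e$ is a nonzero class pulled back from $\Pi$. This is a contradiction.
\end{proof}

\end{document}
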